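\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,stmaryrd,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Pone}{\mathbf{P}^1}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Fu}{\mathrm{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
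\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\Dfp}{D^b_{\mathrm{fp}}(\mathrm{sm}.\,G)}
\newcommand{\Dcoh}{D^b_{\mathrm{coh}}}
\newcommand{\prolim}{\operatorname*{\text{``}lim\text{''}}}
\newcommand{\cInd}{c\text{-}\!\operatorname{Ind}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Res}{Res}
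\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Duality and uniqueness for $\GL_2(\Qp)$]{Duality and uniqueness in the categorical $p$-adic Langlands correspondence for $\GL_2(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\geq 5$, we extend the fully faithful functor of Dotto--Emerton--Gee to smooth representations of $\GL_2(\Qp)$ without a central character, and prove the properties conjectured for it by Emerton--Gee--Hellmann. In particular, it takes the duality $\RHom(-,\cO\br{G})$ to Grothendieck--Serre duality. We then show that these properties determine the functor up to twist by a line bundle.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

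\subsection{Overview of our results}
Let $p\geq 5$ be a prime, let $G=\GL_2(\Qp)$ and $K=\GL_2(\Zp)$, and let $\cO$ be the ring of integers of a finite extension of $\Qp$. For each character $\zeta:\Qp^\times\to\cO^\times$, Dotto, Emerton and Gee \cite[Thm.~1.1.1]{DEG} construct a fully faithful functor $\Fu_\zeta$. It takes finitely presented smooth representations of $G$ with central character $\zeta$ to coherent complexes on the stack of rank two \'etale $(\varphi,\Gamma)$-modules with determinant $\zeta\varepsilon^{-1}$.

The conjecture of Emerton, Gee and Hellmann \cite[\S6.1]{EGH} asks for more. The functor should be defined without fixing the central character, and it should be compatible with duality and with $p$-adic Hodge theory. We prove these statements, and we find all functors that satisfy them.

Put $\Lambda=\cO\br{G}$, and let $\mathrm{sm}.\,G$ be the category of all smooth representations of $G$ on locally $p$-power torsion $\cO$-modules. The category $\Dfp$ of bounded complexes with finitely presented cohomology has the duality
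\[
\bD\pi=\RHom_\Lambda(\pi,\Lambda)[5].
\]
Let $\cX$ be the stack of all rank two projective \'etale $(\varphi,\Gamma)$-modules for $\Qp$ \cite{EG}. Let $\omega_\cX$ be its canonical line bundle and $\iota$ its involution $D\mapsto D^*\otimes\varepsilon^{-1}$. Then $\Dcoh(\cX)$ has the duality
\[
\bD_\cX=\iota^*R\mathcal{H}om(-,\omega_\cX).
\]
Finally, a regular Hodge type and an inertial type, together with a choice of ``crystalline'' or ``semistable'', give a lattice $\Theta$ in a locally algebraic representation of $K$, a Hecke algebra $\cH_\Theta$, and a closed substack $\cX_\Theta$ of $\cX$; see \S\ref{ss:types}.

\begin{thm}[\S\S\ref{ss:def}--\ref{ss:hodge}]\label{thm:A}
There is an $\cO$-linear, exact and fully faithful functor $\Fu:\Dfp\to\Dcoh(\cX)$ with the following properties.
\begin{enumerate}
\item $\Fu=L_\infty\otimes^L_\Lambda-$, for a pro-coherent sheaf $L_\infty$ of right $\Lambda$-modules which is flat over $\cO\br{K}$.
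\item There is an isomorphism of functors $\Fu\circ\bD\cong(\bD_\cX\circ\Fu)[4]$.
\item For every $\Theta$, the sheaf $L_\infty\otimes_{\cO\br{K}}\Theta$ has scheme-theoretic support $\cX_\Theta$, on which it is maximal Cohen--Macaulay of generic rank one.
\item After inverting $p$, the algebra $\cH_\Theta$ acts on this sheaf by the functions that interpolate the classical local Langlands correspondence.
\end{enumerate}
\end{thm}

\begin{thm}[\S\ref{ss:unique}]\label{thm:B}
The $\cO$-linear exact functors $\Dfp\to\Dcoh(\cX)$ satisfying \emph{(1)--(4)} are exactly the functors $\cN\otimes\Fu$, where $\cN$ is a line bundle on $\cX$ with $\iota^*\cN\cong\cN^{-1}$. The functor determines $\cN$ up to isomorphism. In particular, \emph{(1)--(4)} imply full faithfulness.
\end{thm}

\begin{rem}
The main theorem of \cite{DEG} is an input to our proofs, and we inherit its hypothesis $p\geq5$. We prove nothing for $p=2$ or $3$.
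\end{rem}

\subsubsection*{Proving the duality}
The kernel $L_\infty$ is built from Colmez's lattice $D^\natural\boxtimes\Pone\subset D\boxtimes\Pone$. We show that $D\boxtimes\Pone$ has no $K$-cohomology, so that up to a shift the lattice has the same cohomology as the quotient by it. We also show that over a versal ring this quotient is exactly the dual of the lattice for the Tate dual of $D$. This needs an argument at the Steinberg points, where the lattice is not flat over the base and does not commute with base change.

\subsubsection*{Proving uniqueness}
Given a second kernel $L'_\infty$, we use the duality to assemble the $G$-equivariant maps $L'_\infty\to L_\infty$ over the various versal rings into a coherent sheaf on $\cX$. We show that it is a line bundle, and that its local generators are isomorphisms.

\subsubsection*{Relationship with other works}
As far as we know, property (2) and Theorem~\ref{thm:B} are new even with a fixed central character. For a single $(\varphi,\Gamma)$-module, the self-duality of $D^\natural\boxtimes\Pone\subset D\boxtimes\Pone$ is due to Colmez \cite{Col,CD}. Smooth duals of admissible representations are studied in \cite{Koh}. Self-duality statements for patched modules, which come from global Poincar\'e duality, are used in \cite{HW,SW}. Over the deformation ring of a single $\rhobar$ with scalar endomorphisms, other than an extension of $\chi$ by $\chi\omega$, uniqueness was proved in \cite{CEG18}; we rely on that result.

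The other parts of Theorem~\ref{thm:A} are closer to known arguments. We let the central character vary by twisting, as in \cite[\S6]{CEG18} and as anticipated in \cite{JNWE}. Our proof of (3) reverses the multiplicity argument of Kisin \cite{Kis09} and Pa\v{s}k\={u}nas \cite{Pas15}. For locally admissible representations, fully faithful functors were constructed in \cite{JNWE} using \cite{Pas13}, and Dowd \cite{Dow} has extended them to $p=3$.

\subsubsection*{A guide to the paper}
Section~\ref{s:back} contains preliminaries. Section~\ref{s:colmez} proves the two results on $D\boxtimes\Pone$ described above. Section~\ref{s:functor} proves the main theorems. Appendix~\ref{app} supplies the auxiliary fact that $\omega_\cX$ is trivial.

\subsection{Notation and conventions}
Our normalizations are those of \cite{DEG}. Thus $\varepsilon$ is the cyclotomic character, it has Hodge--Tate weight $-1$, and it corresponds to the character $x|x|$ of $\Qp^\times$; its reduction is $\omega$. We write $\varpi$ and $\F$ for a uniformizer and the residue field of $\cO$. We write $Z$ and $B$ for the centre and the upper triangular Borel subgroup of $G$, and put $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $K_1=1+pM_2(\Zp)$. Let $\fa$ be the kernel of $\cO\br{K}\to\F[K/K_1]$. Left and right modules over group rings are identified by $g\mapsto g^{-1}$. Pontrjagin duals are denoted by $\vee$, and $\sigma$ denotes a Serre weight. Derived categories are stable $\infty$-categories, and $\Coh$, $\Pro\Coh$ and $\Dcoh$ are as in \cite[App.~B]{DEG}.

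\section{Background}\label{s:back}

\subsection{The moduli stack}\label{ss:stack}
Let $\cD$ be the universal $(\varphi,\Gamma)$-module on $\cX$. Write $\cX^\zeta$ for the stack of \cite{DEG} with determinant $\zeta\varepsilon^{-1}$. Let $W$ be the formal scheme of characters $\eta$ of $\Qp^\times/\mu_{p-1}$, with coordinates $t=\eta(p)$ and $s=\eta(1+p)-1$. Let $W_k\subset W$ be defined by $s^k=0$. Let $\zeta$ run over the $p-1$ characters that are trivial on $p^{\Z}(1+p\Zp)$, and define
\[
q:\cY\coloneqq\coprod_\zeta\cX^\zeta\times W\longrightarrow\cX,\qquad (D,\eta)\mapsto D\otimes\eta .
\]
A rank one $(\varphi,\Gamma)$-module is a character tensored with a line bundle on the base \cite[\S7.2]{EG}. Let $\det\cD$ and $\ell$ be the character and line bundle attached to $\wedge^2\cD$. Since $p$ is odd, lifting a point along $q$ amounts to choosing a trivialization of $\ell$ and a square root $t$ of $(\varepsilon\det\cD)(p)$. Hence $q$ is affine, smooth and surjective, and
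\begin{equation}\label{eq:qO}
q_*\cO_\cY=\bigoplus_{n\in\Z}\ell^{n}\otimes(\cO_\cX\oplus t\,\cO_\cX).
\end{equation}
The scalar automorphisms $\Gm$ of $\cD$ act on $\ell$ with weight $2$.

By a \emph{chart} we mean a smooth morphism $\Spf A\to\cX$ that lifts to $\cY$, with $A$ Noetherian and complete for an ideal of definition $I$. By a \emph{versal ring} we mean the completion $(R,\fm)$ of a chart at a maximal ideal. Subscripts $A$ and $R$ denote pullback. When working over $R$ we freely enlarge $\cO$ and adjoin power series variables.

Versal rings are normal complete intersections \cite{BIP}, so charts are normal and Gorenstein. By \cite[\S3.4]{DEG}, $R$ is regular unless the semisimplification of its residual representation $\rhobar$ is a twist of $\omega\oplus1$. In this \emph{Steinberg case}, $R$ is a power series ring over a completion of
\begin{equation}\label{eq:S}
\cO\br{a_0,a_1,X_0,X_1}[b_0,b_1,c]/(X_0-b_0c,\ X_1-b_1c,\ a_0b_1+a_1b_0).
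\end{equation}

The tangent complex of $\cX$ is the shifted Herr complex $R\Gamma(\ad\cD)[1]$ \cite{Min}. The determinant $\omega_\cX$ of the cotangent complex is therefore $\det R\Gamma(\ad\cD)$. The functor $R\mathcal{H}om(-,\omega_\cX)$ is defined by descent from charts. On a chart it is $\RHom_A(-,\omega_{\cX,A})$, applied to bounded complexes with finitely generated $I$-power torsion cohomology. By Proposition~\ref{prop:omega} we may, and do, identify $\omega_\cX$ with $\cO_\cX$.

\subsection{Smooth representations and kernels}
Let $\cC\subset\mathrm{sm}.\,G$ be the full subcategory of the representations $\cInd_K^GV$, with $V$ smooth of finite cardinality.

\begin{lem}\label{lem:gen}
$\Dfp$ is the thick subcategory of $\Perf(\Lambda)$ generated by the $\cInd_K^G\sigma$. The functor $\bD$ preserves $\cC$ and $\Dfp$, and $\bD^2\cong\mathrm{id}$.
\end{lem}
\begin{proof}
By \cite[Prop.~E.2.2]{EGH}, $D(\mathrm{sm}.\,G)$ is the full subcategory of $D(\Lambda)$ of complexes with smooth cohomology. The ring $\Lambda$ is coherent (see \cite[\S2.2]{DEG}). The Bruhat--Tits tree gives every $\Lambda$-module a two-term resolution by modules induced from the stabilizers of a vertex and an edge. The completed group rings of these stabilizers have finite global dimension, because $K$ has no $p$-torsion \cite{Ven}. So objects of $\Dfp$ are perfect, and in particular compact.

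By the Artin--Rees property of $\fa$, every $\pi\in D(\mathrm{sm}.\,G)$ satisfies
\begin{equation}\label{eq:AR}
\colim_n\RHom_\Lambda(\cInd_K^G\cO\br{K}/\fa^n,\pi)=\pi .
\end{equation}
Thus the $\cInd_K^G\sigma$ are compact generators, which proves the first claim. The rest follows from Poincar\'e duality, $\RHom_{\cO\br{K}}(V,\cO\br{K})\cong V^\vee[-5]$, and from biduality for perfect complexes.
\end{proof}

The next lemma is a form of \cite[Rem.~6.1.23]{EGH}.

\begin{lem}\label{lem:kernel}
Let $\Phi:\Dfp\to\Dcoh(\cX)$ be an $\cO$-linear exact functor with $\Phi(\cC)\subset\Coh(\cX)$. Then
\[
L_\Phi\coloneqq\prolim_n\Phi(\cInd_K^G\cO\br{K}/\fa^n)
\]
is a right $\Lambda$-module in $\Pro\Coh(\cX)$, flat over $\cO\br{K}$, and $\Phi\cong L_\Phi\otimes^L_\Lambda-$. In particular, $\Phi$ is determined up to isomorphism by the ordinary functor $\Phi|_\cC$.
\end{lem}
\begin{proof}
The inclusion $\Pro\Dfp\to\Pro\Perf(\Lambda)$ has a left adjoint. This fixes $\Dfp$, and by \eqref{eq:AR} it takes $\Lambda$ to $\prolim\cInd_K^G\cO\br{K}/\fa^n\in\Pro\cC$. Composing it with $\Pro\Phi$ extends $\Phi$ to an exact functor on $\Perf(\Lambda)$ taking $\Lambda$ to $L_\Phi$. Such a functor is the tensor product with its value on $\Lambda$. As $L_\Phi$ lies in the heart, the action of $\Lambda$ on it is just a ring homomorphism, determined by $\Phi|_\cC$.

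By Artin--Rees, $V\mapsto\prolim\Phi(\cInd_K^GV/\fa^nV)$ is exact on finitely generated $\cO\br{K}$-modules. It therefore equals $L_\Phi\otimes_{\cO\br{K}}-$, which proves flatness.
\end{proof}

If $A$ is a chart or a versal ring, we write $L_{\Phi,A}$ for the inverse limit of the modules $\Phi(\cInd_K^G\cO\br{K}/\fa^n)_A$. The transition maps are surjective, so $L_{\Phi,A}$ is finitely generated over $A\br{K}$, and $\Phi(\pi)_A=L_{\Phi,A}\otimes^L_\Lambda\pi$ for $\pi\in\Dfp$.

\subsection{Types}\label{ss:types}
For integers $\lambda_1>\lambda_2$ put $V_\lambda=\det^{1-\lambda_1}\otimes\Sym^{\lambda_1-\lambda_2-1}$. Let $\tau$ be an inertial type. Let $\sigma(\tau)$ be either the crystalline or the semistable $K$-type attached to it \cite[\S8.2]{EG}, and let $\Theta$ be a $K$-stable lattice in $V_\lambda\otimes\sigma(\tau)$. We write $\cX_\Theta$ for the corresponding potentially crystalline or semistable stack, and $R_\Theta$ for the resulting quotient of a versal ring $R$. The ring $R_\Theta$ is reduced, $\cO$-flat and equidimensional \cite{Kis08}. The algebra $\cH_\Theta=\End_G(\cInd_K^G\sigma(\tau))$ acts on $\cInd_K^G\Theta[1/p]$.

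Call a closed point $x$ of $\Spec R_\Theta[1/p]$ \emph{generic} if there is no nonzero map $\WD(\rho_x)\to\WD(\rho_x)(1)$. Such points are dense, by \cite{Kis08} and \cite[Thm.~D]{All}. For generic $x$, let $\pi_x$ be the infinite-dimensional irreducible smooth representation attached to $\WD(\rho_x)$. It is normalized so that $\mu_1\oplus\mu_2$ corresponds to the unnormalized induction $\Ind_B^G(\mu_2|\cdot|\otimes\mu_1)$. There is a homomorphism $\Psi:\cH_\Theta\to R_\Theta[1/p]$ whose value at $x$ is the action on the line $\Hom_K(\sigma(\tau),\pi_x)$. In the crystalline case this is \cite[Thm.~4.1]{CEG16}. The semistable case differs only for scalar $\tau$, and then $\Psi$ is given by the trace and determinant of Frobenius. Parts (3) and (4) of Theorem~\ref{thm:A} are assertions about $R_\Theta$ and $\Psi$, for all versal rings $R$.

Let $\cZ(\sigma)\subset\cX$ be the reduced closed substack of those $\rhobar$ having $\sigma$ as a Serre weight, in the convention of \cite[\S3.2]{DEG}. The Breuil--M\'ezard conjecture is known for $G$ \cite{Kis09,Pas15,HT,San}. In its geometric form \cite[\S8.5]{EG}, it is the equality of cycles
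\begin{equation}\label{eq:BM}
[\cX_\Theta\otimes_\cO\F]=\sum_\sigma[\Theta/\varpi:\sigma]\,[\cZ(\sigma)].
\end{equation}

\section{Duality for \texorpdfstring{$D^\natural\boxtimes\Pone$}{D natural box P1}}\label{s:colmez}

\subsection{Recollections}\label{ss:recall}
Let $A$ be a Noetherian $\cO/\varpi^a$-algebra, and let $D$ be a $(\varphi,\Gamma)$-module coming from a point of $\cY(A)$. Put $\delta=\varepsilon^{-1}\det D$ and
\[
M(D)=D\boxtimes_\delta\Pone,\qquad L(D)=D^\natural\boxtimes_\delta\Pone .
\]
These are defined by the formulas of \cite[\S4.5]{DEG}, which make sense for $A$-valued $\delta$.

Twisting $D$ by $\eta$ does not change $D^\natural$. For a local diffeomorphism $f$, it replaces $f_*$ by $f_*\circ m_{\eta\circ f'}$. The derivative of $(ax+b)/(cx+d)$ is $(ad-bc)/(cx+d)^2$, so as in \cite[Prop.~II.1.11]{Col} we obtain
\begin{equation}\label{eq:twist}
M(D\otimes\eta)=M(D)\otimes(\eta\circ\det),\qquad L(D\otimes\eta)=L(D)\otimes(\eta\circ\det).
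\end{equation}
The results of \cite[\S\S4.8--4.9]{DEG} therefore apply to $D$. The module $L(D)$ is a $\Lambda$-stable lattice in $M(D)$, and $\Res_{\Zp}L(D)=D^\natural$. Both $L(D)$ and $D^\natural$ commute with completed flat base change. If $A$ is of finite type, then $L(D)$ is finitely generated over $A\br{K}$ and has the $\fa$-adic topology. Over a chart or a versal ring we define $L$ and $M$ by passing to the limit.

Let $\check D=D^*\otimes\varepsilon$. For $x\in\check D$ and $y\in D$, let $\{x,y\}$ be the residue of $(\sigma_{-1}x)(y)\,dT/(1+T)$. Colmez's pairing $M(\check D)\times M(D)\to A$ is
\[
\{z,z'\}=\{\Res_{\Zp}z,\Res_{\Zp}z'\}+\{\Res_{p\Zp}wz,\Res_{p\Zp}wz'\}.
\]
It is continuous, and compatible with base change and with \eqref{eq:twist}.

Suppose that $A$ is finite. For a finite $A$-module $N$, the lattice $L(D\otimes_AN)$ is $G$-stable, being a summand of the lattice for the algebra $A\oplus N$. The pairing puts $M(\check D)$ and $M(D\otimes_AA^\vee)$ in $G$-equivariant Pontrjagin duality \cite[\S II.1]{Col}. By \cite[Th.~III.21]{CD} the two lattices are exact annihilators of each other, so that
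\begin{equation}\label{eq:orth}
M(\check D)/L(\check D)=L(D\otimes_AA^\vee)^\vee .
\end{equation}
A finite type algebra embeds in the product of its finite quotients. Hence over finite type algebras, charts and versal rings, the pairing is $G$-invariant and vanishes on $L(\check D)\times L(D)$. By continuity it is $\Lambda$-balanced.

\subsection{The cohomology of \texorpdfstring{$D\boxtimes\Pone$}{D box P1}}

\begin{prop}\label{prop:acyclic}
Let $A$ be a finite type $\cO/\varpi^a$-algebra, a chart, or a versal ring. Then $\RHom_\Lambda(\pi,M(D))=0$ for all $\pi\in\Dfp$.
\end{prop}
\begin{proof}
The last two cases follow from the first by passing to the limit. By Lemma~\ref{lem:gen} and Hochschild--Serre, it suffices to show that
\[
R\Gamma(K_1,-)\coloneqq\RHom_{\cO\br{K_1}}(\cO,-)
\]
kills $M(D)$. The group $K_1$ preserves each residue disc of $\Pone$. So $D=D\boxtimes\Zp$ is a $K_1$-module, and $M(D)$ is a summand of $D\oplus wD$. It is thus enough to treat $D$. The lattice $\fM=D^\natural=\Res_{\Zp}L(D)$ is $K_1$-stable. If $u=\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$, then $u-1$ acts on $D$ as $\varphi(T)$. Hence it is invertible on $D$, and $\fM$ is finite over $A\br{u-1}$.

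\emph{Step 1: coefficients in an arbitrary field $k$ of characteristic $p$.} Let $\Omega=k\br{K_1}$, whose associated graded ring is a polynomial ring in four variables. Write $H^i_\fa$ for local cohomology at the augmentation ideal, and let $\vee$ denote the continuous $k$-dual in this step. For a finitely generated $\Omega$-module $N$, the grade of $N$ is $4-\dim N$ \cite[\S5]{AB}. Local duality \cite{Ven} gives $H^i_\fa(N)^\vee=\Ext^{4-i}_\Omega(N,\Omega)$.

Let $\cS$ be the category of those $N$ which have dimension at most one and no nonzero finite-dimensional submodule. Equivalently, $\Ext^i_\Omega(N,\Omega)=0$ for $i\neq3$. By biduality, $N^\dagger=\Ext^3_\Omega(N,\Omega)$ is an exact duality on $\cS$. Let $l(N)$ be the largest length of a filtration of $N$ whose graded pieces are nonzero objects of $\cS$. It is bounded by the multiplicity of $N$, and $l(N^\dagger)=l(N)$. Since $\cS$ is closed under submodules, a surjection $N\to N'$ in $\cS$ has $l(N)\geq l(N')$, with equality only if it is an isomorphism.

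Both $\fM$ and $\fM'=(D/\fM)^\vee$ are finite free over $k\br{u-1}$, so they lie in $\cS$. The quotient $D/\fM$ is smooth, and $H^0_\fa(D)=0$ because $u-1$ is injective. Thus $H^i_\fa(D)=0$ for $i\ne1$, and there is an exact sequence
\[
0\to D/\fM\to H^1_\fa(\fM)\to H^1_\fa(D)\to0 .
\]
Its dual gives a surjection $\fM^\dagger\to\fM'$. The same argument applies to $D^\vee$ with its lattice $\fM'$, and gives a surjection $\fM'^\dagger\to\fM$. Hence $l(\fM)\geq l(\fM')\geq l(\fM)$, and the first surjection is an isomorphism. So $R\Gamma_\fa(D)=0$, and $R\Gamma(K_1,D)=R\Gamma(K_1,R\Gamma_\fa(D))=0$.

\emph{Step 2: general $A$.} A finite free resolution of $\cO$ represents $R\Gamma(K_1,D)$ by a bounded complex of flat $A$-modules, compatibly with passing to quotients of $A$. Such a complex is acyclic if all its fibres are. We may therefore assume that $A$ is a domain with fraction field $k$, and it suffices to show that
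\[
H^i(K_1,D)\otimes_Ak=H^i(K_1,D_k).
\]
The corresponding statement holds for $D/\fM$, because $D_k/D_k^\natural=(D/\fM)\otimes_Ak$. For $\fM$, Poincar\'e duality gives $H^i(K_1,\fM)=\Tor_{4-i}^{A\br{K_1}}(A,\fM)$. The functor $N\mapsto\varprojlim(N/\fa^nN)\otimes_Ak$ is exact on finitely generated $A\br{K_1}$-modules, by Artin--Rees. So it takes a resolution of $\fM$ by finite free modules to one of $D_k^\natural$, and the statement holds for $\fM$ too. The five lemma finishes the proof.
\end{proof}

\subsection{Duality over versal rings}
For a compact module $N$ over a versal ring $R$, put $N^*=\Hom_R^{\mathrm{cont}}(N,R)$.

\begin{prop}\label{prop:lagr}
Let $D$ be the universal family over a versal ring $R$.
\begin{enumerate}
\item Colmez's pairing gives an isomorphism $M(\check D)/L(\check D)\cong L(D)^*$.
\item In the category of compact $R$-modules, $\Ext^i(L(D),R)=0$ for $i>0$.
\end{enumerate}
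\end{prop}
\begin{proof}
By \eqref{eq:twist} we may assume that $D$ has fixed determinant. For an $R$-module $N$ of finite length, let $\cK(N)$ and $\cQ(N)$ be the kernel and cokernel of
\[
L(D)\otimes_RN\to L(D\otimes_RN).
\]
We study them by applying \cite[\S4.9]{DEG} to the algebra $R\oplus N$. They are finite, by \cite[Lem.~4.9.6]{DEG}. Take $N=N_n=(R/\fm^n)^\vee$ and dualize. By \eqref{eq:orth} we obtain exact sequences
\[
0\to\cQ(N_n)^\vee\to\frac{M(\check D/\fm^n)}{L(\check D/\fm^n)}\to\Hom_R^{\mathrm{cont}}(L(D),R/\fm^n)\to\cK(N_n)^\vee\to0 .
\]
The outer terms are finite, the lattices are compact, and the second term has surjective transition maps. In the limit we therefore get an exact sequence
\[
0\to\cQ^\vee\to M(\check D)/L(\check D)\to L(D)^*\to\cK^\vee\to0,
\]
where $\cK=\varinjlim\cK(N_n)$ and $\cQ=\varinjlim\cQ(N_n)$.

Outside the Steinberg case, $\cK(N)=\cQ(N)=0$ for all $N$ by \cite[Lem.~4.9.11]{DEG}, which proves (1). Since $L(-)$ preserves injections, $L(D)$ is then topologically flat, hence projective, which proves (2).

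In the Steinberg case, we twist so that the Galois representation $V$ attached to $D$ has determinant $\varepsilon$ and residual semisimplification $\omega\oplus1$. Put $\fb=(b_0,b_1)$, in the notation of \eqref{eq:S}. The computation of \cite[\S4.10]{DEG}, which applies to any completion of \eqref{eq:S}, describes the largest abelian subrepresentations and quotient:
\[
V^{\mathrm{ab}}=0,\qquad (V\otimes N)^{\mathrm{ab}}=N[c]\oplus N[\fb],\qquad V_{\mathrm{ab}}=R/\fb\oplus R/c .
\]
In each sum, the first character deforms $\omega$ and the second deforms $1$. By \cite[(4.9.10)]{DEG} there is a natural exact sequence, equivariant for $\left(\begin{smallmatrix}\Qp^\times&0\\0&1\end{smallmatrix}\right)$,
\[
0\to\cK(N)\to\Tor_1^R(V_{\mathrm{ab}}\otimes\varepsilon^{-1},N)\to w(V\otimes N)^{\mathrm{ab}}\to\cQ(N)\to0 .
\]
The outer terms are finite $G$-modules with trivial central character, so $\Qp^\times$ acts on them through quadratic characters. On the summands involving $c$ it acts by deformations of $\omega^{-1}$, which is not quadratic as $p\geq5$. These summands therefore cancel, leaving
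\begin{equation}\label{eq:four}
0\to\cK(N)\to\Tor_1^R(R/\fb,N)\to N[\fb]\to\cQ(N)\to0 .
\end{equation}

If $\fb=R$, then (1) follows. Otherwise, let $\chi$ be the diagonal character of $V/\fb V$ that deforms $1$. Then $R/\fb$ is formally smooth over $\cO\br{a_0,a_1}$, which is the universal deformation ring of this character. So the ideal generated by the $\chi(a)-1$ has height two in $R/\fb$. The group $\Qp^\times$ acts by $\chi^{-1}$ on the middle terms of \eqref{eq:four}, and hence trivially on the outer ones. Thus this ideal kills $\cK$ and $\cQ$. Passing to the limit over the $N_n$ and dualizing gives
\[
0\to\cQ^\vee\to R/\fb\to\Ext^1_R(R/\fb,R)\to\cK^\vee\to0 .
\]
Now $R$ is Gorenstein and $R/\fb$ is regular of codimension one, so $\Ext^1_R(R/\fb,R)\cong R/\fb$. The middle arrow is multiplication by an element of $R/\fb$, and its cokernel is supported in codimension two. The element is therefore a unit, which proves (1).

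For (2), the vanishing of $V^{\mathrm{ab}}$ and \cite[\S\S4.7--4.8]{DEG} give an exact sequence
\[
0\to L(D)\to D^\sharp\boxtimes\Qp\to V_{\mathrm{ab}}\to0
\]
of compact $R$-modules, whose middle term is projective. The module $V_{\mathrm{ab}}$ is Cohen--Macaulay of codimension one, so $\Ext^i_R(V_{\mathrm{ab}},R)=0$ for $i\geq2$.
\end{proof}

\section{The functor}\label{s:functor}

\subsection{The definition of the functor}\label{ss:def}
Write $\cX$ as a colimit of closed algebraic substacks $\cX_m$. By flat base change, the modules $L(\cD^*)/\fa^nL(\cD^*)$ descend to coherent sheaves on each $\cX_m$. Letting $m$ and $n$ vary, we obtain as in \cite[\S5.1]{DEG} a pro-coherent sheaf $L_\infty$. We regard it as a right $\Lambda$-module, and put $\Fu=L_\infty\otimes_\Lambda^L-$. The scalar automorphisms $\Gm$ act on $L_\infty$ with weight $-1$.

On $\cX^\zeta$ we have $D^*\cong D\otimes\zeta^{-1}\varepsilon$. By \eqref{eq:twist}, the same construction on $\cX^\zeta$ therefore gives the kernel $L_\zeta$ of $\Fu_\zeta$. Since $W_k$ is flat over $\cO$, we find that
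\begin{equation}\label{eq:qL}
q^*L_\infty|_{\cX^\zeta\times W}=\prolim_kL_\zeta\boxtimes\cO_{W_k},
\end{equation}
where the right action of $G$ on $L_\zeta$ is twisted by $\eta\circ\det$.

Besides the full faithfulness of $\Fu_\zeta$, we use the following result of \cite{DEG}. If $\sigma$ has central character $\zeta$, then $\Fu_\zeta(\cInd_{KZ}^G\sigma)$ is a coherent sheaf. Its scheme-theoretic support is the reduced locus of weight $\sigma$ in $\cX^\zeta$, and it has generic rank one there. This is \cite[Prop.~5.3.20]{DEG}; for the rank when $\sigma$ is a twist of $\Sym^{p-2}$, see \cite[Prop.~3.5.39(2) and (5.3.17)]{DEG}.

\begin{prop}\label{prop:weights}
For $\sigma$ and $\zeta$ as above, $q^*\Fu(\cInd_K^G\sigma)=\Fu_\zeta(\cInd_{KZ}^G\sigma)\boxtimes\cO_{W_1}$. In particular, $\Fu(\cInd_K^G\sigma)$ is a coherent sheaf with cycle $[\cZ(\sigma)]$. The functor $\Fu$ takes values in $\Dcoh(\cX)$ and satisfies Theorem~\ref{thm:A}\emph{(1)}.
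\end{prop}
\begin{proof}
Write $K=K'\times(1+p\Zp)$, where $K'$ consists of the matrices with determinant in $\mu_{p-1}$. The central element $1+p$ acts on \eqref{eq:qL} by $(1+s)^2$, and $(1+s)^2-1$ is a unit multiple of $s$. So the derived coinvariants of $1+p\Zp$ are $L_\zeta\boxtimes\cO_{W_1}$. The ring $\cO\br{KZ}_\zeta$ is the direct factor of $\cO\br{K'}$ on which $\mu_{p-1}$ acts by $\zeta$. Tensoring with $\sigma$ over $\cO\br{K'}$ therefore gives the stated sheaf on $\cX^\zeta\times W$, and zero on the other components of $\cY$.

Coherence can be checked on a smooth cover \cite[\S B.3]{DEG}, so $\Fu$ lands in $\Dcoh(\cX)$ by Lemma~\ref{lem:gen}. Since $L_\infty$ is a pro-system of $\fa$-power torsion sheaves, it equals $L_{\Fu}$. It is thus flat by Lemma~\ref{lem:kernel}.
\end{proof}

For a chart or a versal ring $A$ we write $L_A=L_{\Fu,A}$. This is the module $L(\cD_A^*)$ of \S\ref{ss:recall}; for versal rings, see \cite[Lem.~5.1.23]{DEG}.

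\subsection{Full faithfulness}

\begin{prop}
The functor $\Fu$ is fully faithful.
\end{prop}
\begin{proof}
Consider the maps $\RHom_\Lambda(P,\pi)\to\RHom(L_\infty\otimes^L_\Lambda P,\Fu\pi)$, for $P\in\Perf(\Lambda)$ and $\pi\in\Dfp$. By Lemma~\ref{lem:gen}, it suffices to show that they are isomorphisms for $P=\Lambda$ and $\pi=\cInd_K^G\sigma$. Let $e:\pi\to\RHom(L_\infty,\Fu\pi)$ be the map in this case, and put $\pi_0=\cInd_{KZ}^G\sigma$.

The full faithfulness of $\Fu_\zeta$, with the analogue of \eqref{eq:AR} for a fixed central character, gives $\RHom(L_\zeta,\Fu_\zeta\pi_0)=\pi_0$. By \eqref{eq:qL} and Proposition~\ref{prop:weights}, followed by flat base change,
\begin{align*}
\RHom_\cY(q^*L_\infty,q^*\Fu\pi)&=\RHom_{\cX^\zeta\times W_1}(L_\zeta\boxtimes\cO_{W_1},\Fu_\zeta\pi_0\boxtimes\cO_{W_1})\\
&=\pi_0[t^{\pm1}].
\end{align*}
On the other hand, $L_\infty$ and $\Fu\pi$ both have weight $-1$, so only the term $n=0$ of \eqref{eq:qO} contributes. The left side is thus also $\RHom(L_\infty,\Fu\pi)\oplus t\RHom(L_\infty,\Fu\pi)$.

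Because of the twist in \eqref{eq:qL}, the resulting map $e\oplus te:\pi\oplus t\pi\to\pi_0[t^{\pm1}]$ is
\[
t^i[g,v]\longmapsto t^{i+v_p(\det g)}[g,v]\qquad(i=0,1).
\]
This is a bijection, since $KZ/K=p^{\Z}$ and replacing $g$ by $pg$ multiplies the image by $t^2$. Hence $e$ is an isomorphism.
\end{proof}

\subsection{Duality}\label{ss:duality}
Let $A$ be a chart or a versal ring. The Tate dual of $\cD^*$ is $\cD\otimes\varepsilon=(\iota\cD)^*$. Put
\[
\check L_A=L(\cD_A\otimes\varepsilon),\qquad\check M_A=M(\cD_A\otimes\varepsilon),\qquad\Pi_A=\check M_A/\check L_A .
\]
Thus $\check L_A$ is the kernel of $\iota^*\Fu$ over $A$. Since $\pi\in\Dfp$ is perfect, Proposition~\ref{prop:acyclic} gives
\begin{equation}\label{eq:shift}
(\iota^*\Fu\bD\pi)_A=\RHom_\Lambda(\pi,\check L_A)[5]=\RHom_\Lambda(\pi,\Pi_A)[4].
\end{equation}

Let $\Phi$ be as in Lemma~\ref{lem:kernel}, and let $\beta:L_{\Phi,A}\times\Pi_A\to A$ be an $A$-bilinear and $\Lambda$-balanced pairing. It defines a map $\Pi_A\to\RHom_A(L_{\Phi,A},A)$. We apply $\Ext^4_\Lambda(\pi,-)$ and use adjunction and \eqref{eq:shift}. For $\pi\in\cC$ this gives maps
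\begin{equation}\label{eq:alpha}
\alpha_\beta:(\iota^*\Fu\bD\pi)_A\longrightarrow\Ext^4_A(\Phi(\pi)_A,A).
\end{equation}
They are natural in $\pi$ and in $(\Phi,\beta)$. They also commute with base change along flat maps $A\to A'$ to charts or versal rings, if the pairings do. Indeed, both resulting maps to $\Ext^4_A(\Phi(\pi)_A,A')=\Ext^4_{A'}(\Phi(\pi)_{A'},A')$ are induced by $\Pi_A\to\Hom_A(L_{\Phi,A},A')$.

\begin{prop}\label{prop:dual}
For $\pi\in\cC$, the sheaf $\Fu\pi$ is Cohen--Macaulay of codimension four. For $\Phi=\Fu$ and $\beta$ equal to Colmez's pairing, $\alpha_\beta$ is an isomorphism. Theorem~\ref{thm:A}\emph{(2)} holds.
\end{prop}
\begin{proof}
The first two claims can be checked over a versal ring $R$. The family $\cD_R^*$ is again versal, so $\Pi_R=L_R^*$ by Proposition~\ref{prop:lagr}(1). Let $\pi=\cInd_K^GV$, and let $P_\bullet\to V$ be a finite projective resolution over $\cO\br{K}$. Then $L_R\otimes_{\cO\br{K}}P_\bullet$ is a resolution of the finite $R$-module $(\Fu\pi)_R$ by compact modules. These are acyclic for $(-)^*$, by Proposition~\ref{prop:lagr}(2). Comparing with a resolution of $(\Fu\pi)_R$ by finite free $R$-modules, we see that the natural map
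\[
\RHom_\Lambda(\pi,\Pi_R)=(L_R\otimes_{\cO\br{K}}P_\bullet)^*\longrightarrow\RHom_R((\Fu\pi)_R,R)
\]
is an isomorphism. Its source lies in degree four, by \eqref{eq:shift} and because $\bD\pi\in\cC$. This proves the first two claims.

The maps $\alpha_\beta$ on charts descend to an isomorphism between the restrictions to $\cC$ of $\Fu$ and $(\bD_\cX\circ\Fu\circ\bD)[4]$. These two functors are therefore isomorphic, by Lemma~\ref{lem:kernel}.
\end{proof}

\subsection{Compatibility with \texorpdfstring{$p$}{p}-adic Hodge theory}\label{ss:hodge}
Fix $\Theta$ and a versal ring $R$, and put $\cM=L_R\otimes_{\cO\br{K}}\Theta=L_R\otimes_\Lambda\cInd_K^G\Theta$.

\begin{lem}\label{lem:fibre}
Let $x$ be a generic point of $\Spec R_\Theta[1/p]$, in the sense of \S\ref{ss:types}. The fibre of $\cM$ at $x$ has a nonzero linear form on which $\cH_\Theta$ acts by $x\circ\Psi$.
\end{lem}
\begin{proof}
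We may assume that $x$ is $\cO$-valued and that $\cO$ is large. We will find a unitary Banach representation $\Pi\supset V_\lambda\otimes\pi_x$ and a continuous $G$-invariant pairing between $L_R\otimes_{R,x}\cO$ and $\Pi$, whose kernel in $\Pi$ is finite-dimensional. The pairing is then nonzero on $V_\lambda\otimes\pi_x$. This representation is a quotient of $\cInd_K^G\Theta[1/p]$ on which $\cH_\Theta$ acts by $x\circ\Psi$, so the lemma will follow.

The map $L_R\otimes_{R,x}\cO\to L(\cD_x^*)$ has $\cO$-finite cokernel, by \cite[Lem.~4.9.6]{DEG}. If $\rho_x$ is absolutely irreducible, then $L(\cD_x^*)[1/p]$ is the dual of the representation $\Pi$ that Colmez attaches to $\rho_x\otimes\varepsilon$ \cite[\S II.3]{Col}. Its locally algebraic vectors are $V_\lambda\otimes\pi_x$, by a theorem of Colmez and Emerton \cite[Thm.~1.3]{CDP}.

Otherwise $\rho_x$ has a subcharacter $\chi_1=z^{-\lambda_2}\mu_1$ and a quotient $\chi_2=z^{-\lambda_1}\mu_2$, where $z$ is the identity character of $\Qp^\times$ and the $\mu_i$ are smooth. (A de Rham extension with the weights in the other order splits.) Let $D_1$ be the quotient of $\cD^*_x$ corresponding to $\chi_1^{-1}$, and put $\delta=\varepsilon^{-1}\det\cD_x^*$. The $G$-map $L(\cD_x^*)\to D_1^\natural\boxtimes_\delta\Pone$ has $\cO$-finite cokernel. Indeed, it becomes surjective after applying $\Res_{\Qp}$, and $\Res_{\Qp}$ has $\cO$-finite kernel \cite[\S\S4.2, 4.6]{DEG}. Its target is the space of measures on $\Pone$ that is dual to the continuous induction $\Pi'=\Ind_B^G(\varepsilon\chi_2\otimes\chi_1)$ \cite[\S II.1]{Col}. Moreover $\Pi'$ contains $V_\lambda\otimes\Ind_B^G(\mu_2|\cdot|\otimes\mu_1)^{\mathrm{sm}}$.

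If the monodromy operator of $\rho_x$ vanishes, we can take $\Pi=\Pi'$. If not, then $\mu_1=\mu_2|\cdot|$, and unitarity forces $\chi_1=\varepsilon\chi_2$. In this case we take $\Pi=\Pi'/(\chi_1\circ\det)$. The pairing descends to $\Pi$, because $L_R$ has no nonzero continuous $\SL_2(\Qp)$-invariant linear form. Indeed, \cite[Cor.~4.10.23]{DEG} shows that the coherent sheaves $H^0\Fu_\zeta(\chi\circ\det)$ vanish at all closed points, and so they are zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}\emph{(3)} and \emph{(4)}]
The module $\cM$ is $\cO$-flat, and $\cM/\varpi$ is filtered by the modules $\Fu(\cInd_K^G\sigma)_R$. So $\cM$ is Cohen--Macaulay, by Proposition~\ref{prop:dual}. By Proposition~\ref{prop:weights} and \eqref{eq:BM}, $\cM/\varpi$ and $R_\Theta/\varpi$ have the same cycle. Thus
\[
\sum_\fp\mathrm{length}(\cM_\fp)\,[R/(\fp,\varpi)]=\sum_{\fp'}[R/(\fp',\varpi)],
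\]
where $\fp$ runs over the associated primes of $\cM$ and $\fp'$ over the minimal primes of $R_\Theta$. By Lemma~\ref{lem:fibre}, each $\fp'$ occurs among the $\fp$. Hence the two sets of primes agree, and all the lengths are one. Since $\cM$ embeds in $\bigoplus\cM_\fp$, its annihilator is $\bigcap\fp'$. This proves (3).

For $h\in\cH_\Theta$, Lemma~\ref{lem:fibre} now shows that $h-\Psi(h)$ vanishes on the fibres of $\cM$ at a dense set of points. So it vanishes at the generic points of $\Spec R_\Theta$, and hence on $\cM[1/p]$. This proves (4).
\end{proof}

\subsection{Uniqueness}\label{ss:unique}
Let $\Fu'$ be a second functor satisfying (1)--(4). By (1), Lemma~\ref{lem:kernel} applies to it, and we write $L'_A=L_{\Fu',A}$. By (2), the sheaves $\Fu'\pi$ with $\pi\in\cC$ are Cohen--Macaulay of codimension four. Every Serre weight is the reduction of some $\Theta$, so (3) shows that $\Fu'\pi$ and $\Fu\pi$ have the same cycle. We write $\Hom_G$ for continuous $R[G]$-linear maps.

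We use two known local results. Let $\cU\subset|\cX|$ be the open set where $\rhobar$ has scalar endomorphisms and is not an extension $0\to\chi\omega\to\rhobar\to\chi\to0$. It contains the generic point of $\cZ(\sigma)$ for each non-Steinberg $\sigma$, and so it meets every connected component of $\cX$.
\begin{enumerate}
\item[(a)] \emph{If $R$ is a versal ring at a point of $\cU$, then $L'_R\cong L_R$.} This is the uniqueness of modules with an arithmetic action \cite[\S3.1 and Thm.~4.32]{CEG18}. The axioms there ask for an $R[G]$-module that is finite over $R\br{K}$ and projective over $\cO\br{K}$, and that satisfies (3) and (4) in the crystalline case with $\tau$ trivial.
\item[(b)] Let $R$ be a versal ring at a closed point of $\cX$. After twisting, $L_R$ lies in a single block, and the block is equivalent to the category of compact modules over a ring $E$ \cite{Pas13}. By \cite[Prop.~5.2.14 and \S3.6]{DEG}, $L_R$ corresponds to a finite torsion-free $R$-module $\fW$ with an action of $E$. It is the versal Galois representation, or $R\oplus R\oplus\fb$ in the Steinberg case. By the descriptions given there, \emph{if the Galois representation is absolutely irreducible at a prime $\fp$, then $\fW_\fp$ is free and $E$ spans $\End_{R_\fp}(\fW_\fp)$.} As $R$ is a normal domain, it follows that $\End_G(L_R)=R$.
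\end{enumerate}

\begin{lem}\label{lem:hom}
There is a compatible system $\cN$ of finite reflexive modules $\cN_A$ on the charts of $\cX$, whose sections give pairings $L'_A\times\Pi_A\to A$ as in \S\ref{ss:duality}. For every versal ring $R$ we have $\cN_R=\Hom_G(L'_R,L_R)$, and the pairing given by such a map is the pullback of Colmez's pairing.
\end{lem}
\begin{proof}
Let $A$ be a chart, and let $\Pi_n$ be the cokernel of $\check L_A\to\check M_{A/I^n}$. By \cite[Lem.~5.1.26]{DEG} and \eqref{eq:qL}, the image of this map is a lattice whose formation commutes with flat base change. So $\Pi_n$ is smooth, and $\Pi_{n+1}/I^n=\Pi_n$.

We claim that $\Pi_n$ is finitely generated over $A[G]$. Put $D=\cD_{A/I^n}\otimes\varepsilon$. For $y\in D$ and $m\geq0$ we have
\[
y=\sum_{i=0}^{p^m-1}\begin{pmatrix}p^m&i\\0&1\end{pmatrix}\psi^m\bigl((1+T)^{-i}y\bigr).
\]
For large $m$, all the $\psi^m((1+T)^{-i}y)$ lie in $T^{-1}D^\natural$ \cite[Lem.~4.2.6]{DEG}. As $M(D)=D+wD$, the image of $T^{-1}D^\natural$ generates $\Pi_n$. This image is finite over $A$, which proves the claim.

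Let $C_n$ be the universal target of an $A$-bilinear and $\Lambda$-balanced pairing on $L'_A\times\Pi_n$. For every $A$-module $N$,
\[
\Hom_A(C_n,N)=\Hom_{A[G]}\bigl(\Pi_n,\varinjlim_k\Hom_A(L'_A/L'_A\fa^k,N)\bigr).
\]
This shows that $C_n$ commutes with change of chart. By the claim, $C_n$ is a quotient of $(\Fu'\pi)_A$ for some $\pi\in\cC$. Moreover $C_{n+1}/I^n=C_n$. So $C=\varprojlim C_n$ is a finite $A$-module, and we put $\cN_A=\Hom_A(C,A)$.

Taking $N=R/\fm^j$ and passing to the limit gives $\cN_R=\Hom_G(L'_R,\Hom_R(\Pi_R,R))$. Finally, $\Hom_R(\Pi_R,R)$ is the annihilator of $\check L_R$ in $M(\cD_R^*)$. This annihilator is $L_R$, by Proposition~\ref{prop:lagr}(1) applied to $\cD_R\otimes\varepsilon$.
\end{proof}

For $\Fu'=\Fu$, statement (b) shows that $\cN=\cO_\cX$. Hence
\begin{equation}\label{eq:schur}
\text{the $G$-endomorphisms of $L_\infty$ over any chart or versal ring are scalars.}
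\end{equation}

\begin{lem}\label{lem:line}
$\cN$ is a line bundle.
\end{lem}
\begin{proof}
By (a) and \eqref{eq:schur}, $\cN$ is invertible at the points of $\cU$. Charts are normal, so the rank of $\cN$ is locally constant, and therefore equal to one. Let $R$ be a versal ring at a closed point. If $R$ is regular, then the reflexive rank one module $\cN_R$ is free.

Otherwise, by \eqref{eq:S}, the singular locus of $\Spec R$ is $V(a_0,a_1,b_0,b_1)$, which is irreducible of codimension three. It contains points of $\cU$, namely nonsplit extensions $0\to\chi\to\rhobar\to\chi\omega\to0$. So $\cN_R$ is free in codimension at most three. Complete intersections of dimension at least four are parafactorial \cite[XI, Th.~3.13]{SGA2}, and thus $\cN_R$ is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The maps \eqref{eq:alpha} for $\Phi=\Fu'$ give maps
\[
\cN\otimes\iota^*\Fu\bD\pi\to\mathcal{E}xt^4(\Fu'\pi,\cO_\cX)\qquad(\pi\in\cC).
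\]
Dualizing them and using Proposition~\ref{prop:dual}, we get a natural transformation $u:\cN\otimes\Fu'\to\Fu$ on $\cC$. Over a versal ring it is induced by the evaluation map $\cN_R\otimes L'_R\to L_R$. Both functors satisfy (2), so the dual of $u$ is a transformation $u':\iota^*\cN\otimes\Fu\to\Fu'$. By \eqref{eq:schur}, the composite $uu'$ is multiplication by a section $f$ of the line bundle $(\cN\otimes\iota^*\cN)^{-1}$. The set $\cU$ is $\iota$-stable, so by (a) the section $f$ is a unit on $\cU$. By normality, it is nonzero in every versal ring.

Let $R$ be a versal ring at a closed point, and trivialize the line bundles over it. Then $u$ generates $\Hom_G(L'_R,L_R)$. Duality is bijective on natural transformations, so $u'$ generates $\Hom_G(L_R,L'_R)$. We show that $u$ is injective and that $f$ is a unit.

\emph{Injectivity.} Choose $x_1,\dots,x_d\in R$ giving a system of parameters for the quotient of $R$ defined by $\cX_{\mathrm{red}}$. The modules $L_R/L_R\fa$ and $L'_R/L'_R\fa$ are Cohen--Macaulay with the same cycle. So they are free over $\F\br{x_1,\dots,x_d}$ of the same rank. By flatness over $\cO\br{K_1}$, the modules $L_R$ and $L'_R$ are free of that rank over the Noetherian domain $\cO\br{K_1}\br{x_1,\dots,x_d}$. Now $uu'=f$ is injective, because $L_R\subset M(\cD^*_R)$ is $R$-torsion free. Hence $u$ is invertible over the skew field of fractions, and so it is injective.

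\emph{Invertibility of $f$.} It suffices to show that $f$ lies in no height one prime $\fp$ of $R$. By injectivity, $L'_R$ corresponds under (b) to an $E$-stable $R$-submodule $\fW'\subset\fW$ containing $f\fW$. If the Galois representation is absolutely irreducible at $\fp$, then $\fW'_\fp=\fp^k\fW_\fp\cong\fW_\fp$ for some $k$. The generators $u$ and $u'$ are then both isomorphisms at $\fp$, so $f\notin\fp$.

Otherwise $V(\fp)$ is a component of the reducible locus of $\Spec R$. In the coordinates of \cite[\S3.4]{DEG}, this locus is $V(b)\cup V(c)$ when $\rhobar$ is a generic sum of characters, and $V(b_0,b_1)\cup V(c)$ in the Steinberg case. When $\rhobar$ is scalar it is irreducible, being the image of the scheme of Galois-stable lines, which is regular and connected. In every case, each component contains the nonempty pullback of $\cZ(\sigma)$ for some non-Steinberg $\sigma$ \cite[\S3.5]{DEG}. So $V(\fp)$ contains a point of $\cU$, and again $f\notin\fp$.

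Thus $u$ is an isomorphism at every closed point, hence everywhere. By Lemma~\ref{lem:kernel}, $\Fu'\cong\cN^{-1}\otimes\Fu$.

Conversely, let $\cN$ now be any line bundle. Then $\cN\otimes\Fu$ satisfies (1), (3) and (4), and by \eqref{eq:schur} it determines $\cN$ up to isomorphism. Since
\[
\bD_\cX\circ(\cN\otimes\Fu)[4]\cong\iota^*\cN^{-1}\otimes(\Fu\circ\bD),
\]
it satisfies (2) exactly when $\iota^*\cN\cong\cN^{-1}$.
\end{proof}

\appendix
\numberwithin{equation}{section}
\section{The canonical bundle}\label{app}
The top exterior power of $\ad\cD$ is canonically trivial, so the following proposition gives $\omega_\cX\cong\cO_\cX$. The use of $D^{\psi=0}$ to study determinants of cohomology comes from Nakamura \cite{Nak}, following Colmez.

\begin{prop}\label{prop:omega}
Let $A$ be of finite type over $\cO/\varpi^a$. Let $D$ be a projective \'etale $(\varphi,\Gamma)$-module of rank $r\geq1$ over $A$, with a $\varphi$-invariant basis $v$ of $\wedge^rD$. Then $\det R\Gamma(D)$ has a basis that depends only on $(D,v)$ and is compatible with base change.
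\end{prop}
\begin{proof}
Let $\Delta\subset\Gamma$ be the torsion subgroup. Put $Y_n=\sigma_{1+p^n}-1$, $X=Y_1$ and $N=(D^{\psi=0})^\Delta$.

\emph{Step 1: the structure of $N$.} Fix an $A\br{T}$-lattice $\fM\subset D$. By continuity there are $c_n\to\infty$ with $Y_nT^k\fM\subset T^{k+c_n}\fM$ for all $k\in\Z$. Put $j_n(x)=(1+T)\varphi^n(x)$. Then
\[
Y_nj_n(x)=j_n\bigl(Tx+(1+T)Y_nx\bigr).
\]
For large $n$ it follows that $Y_n$ maps $j_n(T^k\fM)$ bijectively onto $j_n(T^{k+1}\fM)$. It also follows that, for fixed $g\in A((T))$ and $x\in D$,
\begin{equation}\label{eq:approx}
g(Y_n)j_n(x)\equiv j_n(g(T)x)\pmod{Y_n^{c_n-b}j_n(\fM)}.
\end{equation}
Here and below, $b$ denotes a constant independent of $n$. Finally, $D^{\psi=0}$ is the direct sum of the $\sigma_aj_n(D)$ for $a\in(\Z/p^n)^\times$. So $X$ is invertible on $N$, and $N=A((X))\otimes_{A((Y_n))}j_n(D)$.

\emph{Step 2: a basis of $\wedge^rN$.} Write $v=\sum_kx_{k,1}\wedge\dots\wedge x_{k,r}$, and put
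\[
v_n=\sum_kj_n(x_{k,1})\wedge\dots\wedge j_n(x_{k,r})\in\wedge^r_{A((Y_n))}j_n(D).
\]
Let $\fN_n$ be the image of $\wedge^rj_n(\fM)$ in this module. A linear relation among wedges in $\wedge^rD$ follows from finitely many defining relations of the exterior power. By \eqref{eq:approx}, it remains true modulo $Y_n^{c_n-b}\fN_n$ when $T$ is replaced by $Y_n$ and each vector by its image under $j_n$.

Apply this to the relations expressing the wedges of a set of generators of $\fM$ as multiples of $v$. By Nakayama's lemma, $\fN_n\subset Y_n^{-b}A\br{Y_n}v_n$ for large $n$. So $v_n$ generates $\wedge^rj_n(D)$, and $j_n(D)$ is locally generated by $r$ elements. Over each local Artinian quotient $A'$ of $A$, the module $j_n(D)\otimes_AA'$ is $A'$-flat with residual fibre of rank $r$, and hence free of rank $r$ over $A'((Y_n))$. Thus the $(r-1)$st Fitting ideal of $j_n(D)$ vanishes. Consequently $N$ is projective of rank $r$ over $A((X))$, and $v_n$ is a basis of $\wedge^rN$.

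By the same estimate, for large $n$ another expression for $v$ multiplies $v_n$ by an element of $1+Y_nA\br{Y_n}\subset1+XA\br{X}$. The expression $v=\varphi(v)=\sum_k\varphi x_{k,1}\wedge\dots\wedge\varphi x_{k,r}$ produces $v_{n+1}$. So for large $n$, the class of $v_n$ modulo $1+XA\br{X}$ is independent of $n$ and of all choices.

\emph{Step 3: specialization to $X=0$.} Let $C$ be the complex $\psi-1:D^\Delta\to D^\Delta$ of $A\br{X}$-modules, in degrees $1$ and $2$. Since $\psi$ is locally nilpotent on $D/T^{-1}D^\natural$, we may replace $D$ by this lattice, and so $C$ is derived $X$-complete. Its derived reduction modulo $X$ is $R\Gamma(D)$, which is perfect and commutes with base change \cite[\S5.1]{EG}. Hence $C$ is perfect and commutes with base change.

The pair $(1-\varphi,\mathrm{id})$ maps $C$ to the complex $\psi:D^\Delta\to D^\Delta$, which is quasi-isomorphic to $N[-1]$. The operator $1-\varphi$ is bijective on the lattice $D^{++}$, and $X$ is locally nilpotent on $D/D^{++}$. Therefore $C[1/X]\cong N[-1]$.

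Locally on $\Spec A$, choose a basis $e$ of $(\det C)^{-1}$, and write $v_n=ge$ with $g\in A((X))^\times$. By \cite{CC} there is a unique factorization $g=X^mg_0g_+g_-$ in which $g_0\in A^\times$, $g_+\in1+XA\br{X}$, and $g_--1\in X^{-1}A[X^{-1}]$ is nilpotent. The map $g\mapsto g_0$ is a homomorphism, and on $A\br{X}^\times$ it is evaluation at $X=0$. So $g_0\cdot(e\bmod X)$ is independent of $e$, and of $n$ when $n$ is large. It is a basis of $(\det R\Gamma(D))^{-1}$, and its construction commutes with base change.
\end{proof}

\end{document}
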